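\documentclass[a4paper,reqno,oneside,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rr}{\rightrightarrows}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\id}{\operatorname{id}}

\title{Stability of compact foliations with minimal leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove that a foliation of a Riemannian manifold by compact minimal leaves has finite holonomy groups, so that its holonomy groupoid is proper and its leaf space is an orbifold. The manifold need not be compact or complete. This answers a question raised by Rummler in 1979 and extends Wadsley's theorem on geodesic circle foliations to leaves of every dimension. We deduce it from a gap theorem for arbitrary smooth foliations with compact leaves: in codimension $q$, the volume of the leaves is either bounded near a given point or fails to be in $L^{q(2q-1)}$ on every neighborhood of it. We give applications to calibrated foliations and to families of closed minimal submanifolds of any codimension.
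\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the stability problem for foliations all of whose leaves are compact. By Reeb's theorem, a compact leaf with finite holonomy has a saturated neighborhood which is the quotient of a product foliation by a finite group. A foliation with compact leaves is called \textbf{stable} if every leaf is of this kind. Stability is equivalent to the Hausdorff property of the leaf space, to the properness of the holonomy groupoid, and to the local boundedness of the function which assigns to each point the volume of its leaf, see \cite{E2,MM}.

Compactness of the leaves does not imply stability, and whether the ambient manifold is compact makes a real difference. On compact manifolds stability holds in codimension two, by the theorems of Epstein \cite{E1}, Edwards, Millett and Sullivan \cite{EMS} and Vogt \cite{V}. It fails in higher codimension, as shown by Sullivan \cite{S1} and by Epstein and Vogt \cite{EV}. On noncompact manifolds it fails already in codimension two \cite{Re,E1}.

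It is therefore natural to look for geometric conditions which force stability. Wadsley proved in \cite{W} that a foliation of a Riemannian manifold by closed geodesics is stable, whether or not the manifold is compact. A well known consequence is that if all geodesics of a connected Riemannian manifold are closed then they have a common period. For leaves of higher dimension, Rummler showed in \cite{Ru} that a foliation of a \emph{compact} Riemannian manifold by compact minimal leaves is stable, and he asked whether the compactness of the manifold is needed. The question is recalled in the recent work of Lange \cite[\S 1]{La}, who answers it for foliations of a projectivized cotangent bundle by Legendrian lifts of minimal hypersurfaces. His proof depends on the real projective structure carried by Legendrian leaves.

In this work we answer Rummler's question in general: \emph{every foliation of a Riemannian manifold by compact minimal leaves is stable}. In fact it is enough that the mean curvature form be basic.

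The answer comes from a result about arbitrary foliations with compact leaves. The union of the leaves with infinite holonomy is called the \textbf{bad set}. The Moving Leaf Proposition of \cite{EMS} says, under orientability assumptions, that a compact nonempty bad set is approached by an isotopy of leaves of unbounded volume. We prove a local and quantitative form of this statement, with no compactness or orientability assumption. In codimension $q$, a dense set of bad points $y$ can be touched by a transversal ball which avoids the bad set, and in which the leaf through almost every point $p$ has volume at least $c\,|p-y|^{-1/(2q-1)}$. Thus the volume function cannot be unbounded and have only mild singularities: it is locally bounded as soon as it lies in $L^{q(2q-1)}_{\mathrm{loc}}$.

Several ingredients of the proof are classical. The use of a Baire-generic bad leaf, whose holonomy fixes the nearby bad leaves, goes back to Montgomery \cite{Mo}, and we follow the scheme in which it appears in \cite{E1,E2,EMS}. The first variation of volume is used as in \cite{W,Ru}. The observation that bounded volume near a leaf, even on one side only, makes its linear holonomy finite is also a step in \cite{La}. We combine these ideas to produce a single holonomy transformation which has no generic periodic points along a tangent ball, and then we estimate how slowly its orbits move away from the point of tangency.

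Let us describe the contents of each section. In Section \ref{S:2} we fix notation and collect the facts we need about holonomy and the volume function. In Section \ref{S:3} we study holonomy near the bad set, the outcome being Proposition \ref{Aperiodic}. In Section \ref{S:4} we prove Theorem \ref{MovingLeaf}, our version of the moving leaf theorem, and the integrability criterion of Corollary \ref{Gap}. In Section \ref{S:5} we prove Theorem \ref{Main}, which answers Rummler's question, and we gather the resulting characterizations of stability in Theorem \ref{Equivalences}. Section \ref{S:6} contains applications, among them a Wadsley theorem for closed minimal submanifolds of any codimension. It ends with an example which shows that the integrability exponent has to grow with $q$.

\section{Preliminaries}\label{S:2}

This section recalls the local structure of a foliation around a compact leaf. Our general references are \cite{E2,MM}. Manifolds are smooth, Hausdorff, second countable and without boundary. Throughout the paper $\F$ is a smooth foliation of a manifold $M$, of dimension $k\geq 1$ and codimension $q\geq 1$, which is \textbf{compact} in the sense that all of its leaves are compact. The leaf through $x$ is denoted by $L_x$.

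\subsection{The holonomy groupoid}

The orbits of the holonomy groupoid $\Hol(M,\F)\rr M$ are the leaves of $\F$. Its isotropy group $\Gamma_x$ at $x$ is the \textbf{holonomy group} of $L_x$, which is a group of germs at $x$ of diffeomorphisms of a transversal. Taking derivatives at $x$ gives the \textbf{normal representation} of $\Gamma_x$.

We use Reeb's stability theorem, together with the linearization of finite group actions, in the following form \cite[Ch.~2]{MM}. Suppose that $\Gamma=\Gamma_x$ is finite. Then its normal representation is faithful, and a saturated neighborhood of $L_x$ is isomorphic to the \textbf{linear model}
\begin{equation}\label{eq:model}
(\widetilde{L}\times E)/\Gamma.
\end{equation}
Here $\widetilde{L}$ is the holonomy cover of $L_x$, which is compact and connected, and $E\subset\R^q$ is an open ball on which $\Gamma$ acts faithfully by orthogonal maps. The leaves are the images of the submanifolds $\widetilde{L}\times\{e\}$. The holonomy group of such a leaf is the stabilizer of $e$, and the order of this stabilizer is the degree with which $\widetilde{L}\times\{e\}$ covers the leaf.

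\begin{definition}
The \textbf{bad set} of $\F$ is $B=\{x\in M:\Gamma_x\text{ is infinite}\}$. We say that $\F$ is \textbf{stable} if $B=\emptyset$. We write $U=M\setminus B$ and $U_0=\{x\in M:\Gamma_x=1\}$.
\end{definition}

The linear model shows that $U$ and $U_0$ are open and saturated, and that $U\setminus U_0$ meets each transversal in a set of measure zero. Stability is equivalent to the properness of $\Hol(M,\F)\rr M$, and it implies that the leaf space $M/\F$ is a Hausdorff orbifold \cite[Ch.~2 and 5]{MM}.

\subsection{Generators around a compact leaf}\label{S:2.2}

Fix any point $x\in M$ and put $L=L_x$. Choose a tubular neighborhood $\rho:N\to L$ whose fibers are transverse to $\F$. Cover $L$ by finitely many small geodesically convex open balls $V_a$, with $x\in V_1$. Choose a path in $L$ from $x$ to each $V_a$, constant for $a=1$. Finally, identify a neighborhood of $x$ in $\rho^{-1}(x)$ with an open ball $T\subset\R^q$ centered at $x=0$. Distances and balls in $T$ will always be Euclidean.

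If $T$ is small, we can lift the paths and the sets $V_a$ to the leaf through any $p\in T$. This gives plaques $V_a(p)\subset L_p$ which are graphs over $V_a$. For fixed $a$ they depend smoothly on $p$ and are pairwise disjoint. Whenever $V_a\cap V_b\neq\emptyset$ there is an open embedding
$$h_{ab}:T_0\to T,\qquad h_{ab}(0)=0,$$
defined on a smaller ball $T_0$ centered at $0$, such that $V_a(p)$ and $V_b(h_{ab}(p))$ agree over $V_a\cap V_b$. The maps $h_{ab}$ and $h_{ba}$ are inverse to each other where their composition is defined.

We call the maps $h_{ab}$ the \textbf{generators} at $x$. A \textbf{word} is a composition of generators, taken on its natural domain. The construction has the following two properties.
\begin{itemize}
\item[(H1)] A word $g$ satisfies $g(p)\in L_p$. If $g(p)=p$, then the germ of $g$ at $p$ belongs to $\Gamma_p$.
\item[(H2)] If $p\in T_0$ is fixed by all generators, then the plaques $V_a(p)$ fit together into a copy of $L$, which is the leaf $L_p$. In this case $\Gamma_p$ consists of the germs of words at $p$.
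\end{itemize}
Note that (H2) always applies to $p=0$.

\subsection{The volume function}

A \textbf{leafwise density} is a continuous positive section $\chi$ of the density bundle of $T\F$. For instance, a Riemannian metric on $M$ induces one. The associated \textbf{volume function} is
$$\vol:M\to(0,\infty),\qquad \vol(x)=\int_{L_x}\chi.$$
From now on a leafwise density is fixed. The next lemma is standard \cite{E2,EMS}, and we include its short proof.

\begin{lemma}\label{VolumeLemma}
The function $\vol$ is lower semicontinuous. Moreover:
\begin{itemize}
\item[i)] If the transversal $T$ at $x$ is small enough, then
\begin{equation}\label{eq:count}
\vol(p)\geq \tfrac34\vol(x)\cdot\#(L_p\cap T)\qquad\text{for all }p\in T.
\end{equation}
In particular, the sets $L_p\cap T$ are finite.
\item[ii)] Let $Y\subset M$ be closed and saturated. For $x$ in a dense subset of $Y$, the ball $T_0$ can be chosen so that all generators at $x$ fix $Y\cap T_0$ pointwise.
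\end{itemize}
\end{lemma}

\begin{proof}
Let $\{\varphi_a\}$ be a partition of unity on $L$ subordinate to $\{V_a\}$, and set
$$m(p)=\sum_a\int_{V_a(p)}(\varphi_a\circ\rho)\,\chi,\qquad p\in T.$$
This function is continuous and $m(0)=\vol(x)$. Since the plaques over a given $V_a$ are disjoint, we have
$$\vol(p)\geq\sum_{p'\in L_p\cap T}m(p')\geq m(p).$$
As $\vol$ is constant on leaves, this proves both lower semicontinuity at $x$ and i).

A real valued lower semicontinuous function on the locally compact metrizable space $Y$ is continuous at a dense set of points, by Baire's theorem. Let $x$ be a point of continuity of $\vol|_Y$. Take $T$ as in i), and shrink $T_0$ so that $\vol<\frac32\vol(x)$ on $Y\cap T_0$. For $p\in Y\cap T_0$, inequality \eqref{eq:count} gives $L_p\cap T=\{p\}$. Hence every generator fixes $p$.
\end{proof}

We always take $T$ so small that \eqref{eq:count} holds. Applying ii) to $Y=M$ shows that $U_0$ is dense in $M$. Since $B$ is saturated, it follows that $T\setminus B$ is dense in every transversal $T$.

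\section{Holonomy near the bad set}\label{S:3}

Our aim here is to find a word which is far from periodic on a ball touching the bad set. We begin with two elementary facts. The first is a unique continuation property which holds away from $B$.

\begin{lemma}\label{Continuation}
Let $g$ be a word defined on a connected open set $W\subset T\setminus B$. Suppose that $g$ is the identity on a nonempty open subset of $W$, or that $g$ fixes a point of $W\cap U_0$. Then $g$ is the identity on $W$.
\end{lemma}

\begin{proof}
Let $Z\subset W$ be the open set of points near which $g$ is the identity. It is nonempty in both cases, in the second one because of (H1). If $p\in W$ lies in the closure of $Z$, then $g(p)=p$ and $dg(p)=\id$. By (H1) the germ of $g$ at $p$ belongs to $\Gamma_p$. This group is finite, so its normal representation is faithful and the germ is trivial. Thus $Z$ is closed in $W$, and $Z=W$.
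\end{proof}

\begin{lemma}\label{TangentIdentity}
Let $g$ be a smooth map defined near $y\in\R^q$, with $g(y)=y$ and $dg(y)=\id$, and let $m\geq1$. Then every fixed point of $g^m$ close enough to $y$ is fixed by $g$.
\end{lemma}

\begin{proof}
The map $\phi=\id+g+\dots+g^{m-1}$ has derivative $m\cdot\id$ at $y$, so it is injective near $y$. The claim follows from the identity $\phi(g(p))-\phi(p)=g^m(p)-p$.
\end{proof}

We say that $x\in B$ is a \textbf{generic bad point} if $T_0$ can be chosen so that the generators at $x$ fix $B\cap T_0$ pointwise. These points are dense in $B$ by Lemma \ref{VolumeLemma}. For the rest of this section we fix a generic bad point $x$, together with such a choice of $T_0$.

\begin{definition}
A \textbf{tangent ball} is a pair $(D,y)$, where $D$ is an open ball with $\overline{D}\subset T_0$ and $D\cap B=\emptyset$, and where $y\in\partial D\cap B$. A word $g$ is \textbf{periodic along} $(D,y)$ if there are an integer $m\geq1$ and a neighborhood $W$ of $y$ such that $g^m$ is the identity on $D\cap W$.
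\end{definition}

Since $y\in B\cap T_0$, every word is defined near $y$ and fixes $y$.

\begin{lemma}\label{PeriodicCase}
Let $(D,y)$ be a tangent ball along which every word is periodic. Then:
\begin{itemize}
\item[i)] every word $g$ with $dg(y)=\id$ is the identity on the points of $D$ close to $y$, and
\item[ii)] the group $\Lambda=\{dg(y): g\text{ is a word}\}\subset\mathrm{GL}(q,\R)$ has order at most two.
\end{itemize}
\end{lemma}

\begin{proof}
Item i) is immediate from Lemma \ref{TangentIdentity}.

Let us prove ii). Each word has a power which is the identity on an open set whose closure contains $y$. Hence every element of $\Lambda$ has finite order. By Schur's theorem, a finitely generated subgroup of $\mathrm{GL}(q,\mathbb{C})$ all of whose elements have finite order is finite \cite[\S 36]{CR}. So $\Lambda$ is finite. Consider its fixed subspace
$$V=\bigcap_{a,b}\ker\big(dh_{ab}(y)-\id\big).$$

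Suppose that $V$ has codimension at least two. Then two of the scalar components of the maps $p\mapsto h_{ab}(p)-p$ have independent differentials at $y$. Near $y$ their common zero set is a submanifold $S$ of codimension two. It contains the points of $B\cap T_0$ close to $y$, because these are fixed by the generators. For every small ball $W$ centered at $y$, the set $W\setminus S$ is connected and dense in $W$, and therefore so is $W\setminus B$.

Now let $g$ be a word with $dg(y)=\id$, and take such a ball $W$ inside the domain of $g$. By i), $g$ is the identity on a nonempty open subset of $W\setminus B$. By Lemma \ref{Continuation} it is the identity on $W\setminus B$, and hence on $W$. In view of (H2), this shows that the normal representation $\Gamma_y\to\Lambda$ is injective. Then $\Gamma_y$ is finite, which contradicts $y\in B$.

Thus $V$ has codimension at most one. The finite group $\Lambda$ preserves an inner product and fixes $V$ pointwise, so it acts faithfully by isometries on a space of dimension at most one. Its order is therefore at most two.
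\end{proof}

The bound in ii) does not depend on the tangent ball. This is what allows us to transfer information from the points of tangency back to $x$.

\begin{proposition}\label{Aperiodic}
Every neighborhood of $x$ in $T_0$ contains the closure of a tangent ball $(D,y)$ along which some word is not periodic.
\end{proposition}

\begin{proof}
Suppose that some neighborhood does not. Choose $r>0$ so that the closed ball of radius $2r$ about $0$ lies in this neighborhood, and so that all words of length at most four are defined on it.

Take $p\in T\setminus B$ with $|p|<r$, and let $D$ be the largest open ball centered at $p$ which misses $B$. Its radius is at most $|p|$, because $0\in B$. As $B$ is closed, there is a point $y\in\partial D\cap B$. Then $(D,y)$ is a tangent ball along which every word is periodic.

Let $g$ be the square of a generator or the commutator of two generators, where $h_{ba}$ is used as the inverse of $h_{ab}$. By Lemma \ref{PeriodicCase} ii) we have $dg(y)=\id$. By Lemma \ref{PeriodicCase} i), $g$ is then the identity on a nonempty open subset of $D$. Since $g$ has length at most four, it is defined on all of $D$, and Lemma \ref{Continuation} gives $g(p)=p$.

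The points $p$ under consideration are dense in the ball of radius $r$, so each such $g$ is the identity near $0$. By (H2), the group $\Gamma_x$ is generated by finitely many commuting elements of order at most two. Hence it is finite, which contradicts $x\in B$.
\end{proof}

\section{The moving leaf theorem}\label{S:4}

We now turn Proposition \ref{Aperiodic} into a lower bound for the volume function. For this we need to know that the orbit of a point close to $y$ stays in the transversal for a long time. The first step is a well known consequence of the compactness of the leaves.

\begin{lemma}\label{Spectrum}
If a word $g$ fixes $y\in T_0$, then all complex eigenvalues of $dg(y)$ have modulus at most one.
\end{lemma}

\begin{proof}
Otherwise the local diffeomorphism $g$ has a strong unstable manifold of positive dimension at $y$, see \cite{HPS}. Thus there is a point $z\neq y$ whose backward iterates $g^{-j}(z)$ are all defined and converge to $y$. These points are pairwise distinct and lie in $L_z\cap T$, which is finite by Lemma \ref{VolumeLemma}. This is a contradiction.
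\end{proof}

\begin{lemma}\label{SlowEscape}
Let $g:W\to\R^q$ be a smooth map on an open neighborhood $W$ of $0\in\R^q$. Suppose that $g(0)=0$ and that all eigenvalues of $dg(0)$ have modulus at most one. Then there is a constant $c_0>0$ with the following property. For all sufficiently small $\delta>0$ and all integers
$$0\leq j\leq c_0\,\delta^{-1/(2q-1)},$$
the iterate $g^j$ is defined on the ball $\{|z|<\delta\}$ and maps it into $W$.
\end{lemma}

\begin{proof}
Choose unitary coordinates $z_1,\dots,z_q$ on $\mathbb{C}^q\supset\R^q$ in which $A=dg(0)$ is upper triangular. For $0<\epsilon\leq1$ consider the norm
$$\|z\|_\epsilon=\max_i\,\epsilon^{q-i}|z_i|,\qquad\text{which satisfies}\qquad \|z\|_\epsilon\leq|z|\leq\sqrt{q}\,\epsilon^{1-q}\|z\|_\epsilon.$$
The diagonal entries of $A$ have modulus at most one, and $\epsilon^{q-i}|z_l|\leq\epsilon\|z\|_\epsilon$ whenever $l>i$. Hence
$$\|Az\|_\epsilon\leq(1+K_1\epsilon)\|z\|_\epsilon,$$
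where $K_1$ does not depend on $\epsilon$. By Taylor's formula there are $r,K_2>0$ such that every $z\in\R^q$ with $|z|\leq r$ lies in $W$ and satisfies $|g(z)-Az|\leq K_2|z|^2$.

Assume that $\sqrt{q}\,\epsilon^q\leq r$, and let $z\in\R^q$ satisfy $\|z\|_\epsilon\leq\epsilon^{2q-1}$. Then $|z|\leq\sqrt{q}\,\epsilon^q\leq r$, so $z\in W$, and
$$|z|^2\leq q\,\epsilon^{2-2q}\|z\|_\epsilon^2\leq q\,\epsilon\,\|z\|_\epsilon.$$
With $K=K_1+qK_2$ we obtain
$$\|g(z)\|_\epsilon\leq(1+K\epsilon)\|z\|_\epsilon.$$
Since $(1+K\epsilon)^j\leq e^K$ for $j\leq1/\epsilon$, induction on $j$ shows the following: if $|z|\leq e^{-K}\epsilon^{2q-1}$, then for all $j\leq1/\epsilon$ the point $g^j(z)$ is defined, satisfies $\|g^j(z)\|_\epsilon\leq\epsilon^{2q-1}$, and so lies in $W$. It remains to put $\delta=e^{-K}\epsilon^{2q-1}$ and $c_0=e^{-K/(2q-1)}$.
\end{proof}

We have now all we need for our main technical result.

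\begin{theorem}[Local moving leaf theorem]\label{MovingLeaf}
Let $\F$ be a compact foliation of codimension $q$ on a manifold $M$, equipped with a leafwise density. For every $y$ in a dense subset of the bad set $B$ there are a transversal $T\subset\R^q$ through $y$, an open ball $D$ with
$$\overline{D}\subset T,\qquad D\cap B=\emptyset,\qquad y\in\partial D,$$
and a constant $c>0$ such that
\begin{equation}\label{eq:growth}
\vol(p)\geq c\,|p-y|^{-1/(2q-1)}
\end{equation}
for all $p\in D\cap U_0$ close to $y$. The set $D\cap U_0$ has full measure in $D$.
\end{theorem}

\begin{proof}
Let $x$ be a generic bad point. Proposition \ref{Aperiodic} provides, arbitrarily close to $x$, a tangent ball $(D,y)$ and a word $g$ which is not periodic along it. Generic bad points are dense in $B$, so it suffices to prove \eqref{eq:growth} for this pair.

By Lemma \ref{Spectrum}, we may apply Lemma \ref{SlowEscape} to $g$ on a neighborhood $W\subset T_0$ of $y$. Let $p\in D\cap U_0$ be close to $y$, and set
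$$\delta=2|p-y|,\qquad n=\big\lfloor c_0\,\delta^{-1/(2q-1)}\big\rfloor,\qquad D_\delta=\{z\in D:|z-y|<\delta\}.$$
The set $D_\delta$ is open and convex, it contains $p$ and it misses $B$. The words $g,g^2,\dots,g^n$ are all defined on it.

We claim that the points $p,g(p),\dots,g^n(p)$ are distinct. If not, then since $g$ is injective we have $g^m(p)=p$ for some $1\leq m\leq n$. As $p\in U_0$, Lemma \ref{Continuation} shows that $g^m$ is the identity on $D_\delta$. Then $g$ is periodic along $(D,y)$, contrary to its choice.

Hence $L_p\cap T$ has at least $n+1$ points, and \eqref{eq:count} gives
$$\vol(p)\geq\tfrac34\vol(x)\,c_0\,\big(2|p-y|\big)^{-1/(2q-1)}.$$
This is \eqref{eq:growth}. The last assertion holds because $D\subset U$.
\end{proof}

In particular, the bad set can be detected by an integral.

\begin{corollary}[Gap theorem]\label{Gap}
For a point $x\in M$ the following conditions are equivalent:
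\begin{itemize}
\item[i)] the leaf $L_x$ has finite holonomy;
\item[ii)] the function $\vol$ is bounded near $x$;
\item[iii)] the function $\vol^{\,q(2q-1)}$ is integrable on some neighborhood of $x$.
\end{itemize}
\end{corollary}

\begin{proof}
The linear model \eqref{eq:model} shows that i) implies ii), and clearly ii) implies iii). Suppose that $x\in B$. Then every open neighborhood of $x$ contains a point $y$ as in Theorem \ref{MovingLeaf}. Almost everywhere on $D$ near $y$, the function $\vol^{\,q(2q-1)}$ is bounded below by a positive multiple of $|p-y|^{-q}$. The latter is not integrable on $D$ near $y$, since $D$ contains a truncated open cone with vertex $y$. Fubini's theorem in a foliation chart around $y$ now shows that iii) fails.
\end{proof}

\begin{remark}
The equivalence of i) and ii) is classical \cite{E2}. The new implication is the one from iii) to i).
\end{remark}

\section{Minimal leaves}\label{S:5}

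We are ready to address Rummler's question. On the open set $U$ it is convenient to replace the volume function by the \textbf{covering volume}
$$v:U\to(0,\infty),\qquad v(x)=|\Gamma_x|\cdot\vol(x).$$
In the linear model \eqref{eq:model}, the value of $v$ on the leaf determined by $e\in E$ is the volume of $\widetilde{L}\times\{e\}$ for the lifted density. Therefore $v$ is continuous, and it is smooth when $\chi$ is smooth.

\subsection{Stationary densities}

We first isolate the property of minimal leaves which matters for us.

\begin{definition}
A leafwise density is \textbf{stationary} if its volume function is locally constant on $U_0$.
\end{definition}

\begin{proposition}\label{Stationary}
A compact foliation which admits a stationary leafwise density is stable. If in addition $M$ is connected, then there is a constant $V>0$ such that $\vol(x)=V/|\Gamma_x|$ for all $x\in M$.
\end{proposition}

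\begin{proof}
In a linear model, $U_0$ corresponds to the complement in $E$ of finitely many proper linear subspaces. This set is dense and has finitely many components, and on each of them $v=\vol$ is constant. By continuity $v$ takes finitely many values on $E$, so it is constant there. Thus $v$ is locally constant on $U$.

If $B\neq\emptyset$, take a ball $D\subset U$ as in Theorem \ref{MovingLeaf}. Then $v$ is constant on $D$, so $\vol\leq v$ is bounded on $D$. This contradicts \eqref{eq:growth}. Hence $U=M$, and the last assertion follows as well.
\end{proof}

\subsection{Rummler's question}

Let $M$ carry a Riemannian metric, and let $\chi$ be the induced leafwise density. Denote by $H$ the trace of the second fundamental form of the leaves. The \textbf{mean curvature form} of $\F$ is the $1$-form $\kappa=\langle H,\cdot\rangle$, and the leaves are \textbf{minimal} if $\kappa=0$. Recall that a form is \textbf{basic} if in foliation charts it is pulled back from the space of plaques.

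\begin{theorem}\label{Main}
Let $\F$ be a compact foliation of an arbitrary Riemannian manifold $M$. If the leaves are minimal, or more generally if the mean curvature form is basic, then $\F$ is stable. When the leaves are minimal and $M$ is connected, there is a constant $V>0$ such that each leaf $L_x$ has volume $V/|\Gamma_x|$.
\end{theorem}

\begin{proof}
Consider a linear model, and let $f:\widetilde{L}\times E\to M$ be the natural map. We regard $f$ as a family of immersions of the closed manifold $\widetilde{L}$. For $w\in\R^q$ the first variation formula reads
$$\partial_wv(e)=-\int_{\widetilde{L}\times\{e\}}(f^*\kappa)(\partial_w)\,f^*\chi.$$
If $\kappa$ is basic, then $(f^*\kappa)(\partial_w)$ is constant on the connected manifold $\widetilde{L}\times\{e\}$. Therefore
$$d\log v=-\kappa\qquad\text{on }U.$$

Suppose that $B\neq\emptyset$, and take $D$ as in Theorem \ref{MovingLeaf}. The form $\kappa$ is smooth on all of $M$, so its restriction to $T$ is bounded on the compact set $\overline{D}$. As $D$ is convex and bounded, $\log v$ is bounded on $D$. Then $\vol\leq v$ is bounded on $D$, which contradicts \eqref{eq:growth}. So $\F$ is stable. If $\kappa=0$, then $dv=0$ on $U=M$, which gives the last statement.
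\end{proof}

\begin{remark}
The result is local. If the leaves of a compact foliation which meet an open set $O\subset M$ are minimal, then $O\cap B=\emptyset$. Indeed, otherwise the ball $D$ could be chosen inside $O$, and the first variation formula would make $v$ constant on $D$.
\end{remark}

Rummler also proved that the leaves of a stable foliation can be made minimal \cite{Ru}. Together with our results, this yields a characterization which is valid on every manifold.

\begin{theorem}\label{Equivalences}
For a compact foliation $\F$ of codimension $q$ on a manifold $M$, the following conditions are equivalent:
\begin{itemize}
\item[i)] $\F$ is stable, that is, $\Hol(M,\F)\rr M$ is proper;
\item[ii)] the leaves are minimal for some Riemannian metric;
\item[iii)] the mean curvature form is basic for some Riemannian metric;
\item[iv)] the volume function of some leafwise density, equivalently of every leafwise density, belongs to $L^{q(2q-1)}_{\mathrm{loc}}(M)$.
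\end{itemize}
\end{theorem}

\begin{proof}
Conditions i) and iv) are equivalent by Corollary \ref{Gap}. Clearly ii) implies iii), and iii) implies i) by Theorem \ref{Main}. The implication from i) to ii) is Rummler's. We give an argument to make clear that $M$ need not be compact.

Choose a smooth metric on $T\F$. Its covering volume $v$ is smooth on $M$ and constant on leaves, so after multiplying the metric by $v^{-2/k}$ we may assume that $v=1$. Let $\chi$ be the resulting density. Given a splitting $\sigma:TM/T\F\to TM$, extend the metric to $TM$ so that the image of $\sigma$ is orthogonal to $T\F$. If $w$ is a local section of $TM/T\F$ which is parallel along the leaves, then the flow of $\sigma(w)$ preserves $\F$, and
$$\mathcal{L}_{\sigma(w)}\chi=-\kappa(\sigma(w))\,\chi.$$
So we need a splitting for which all these Lie derivatives vanish.

On the cover $\widetilde{L}\times E$ of a linear model write $\mathcal{L}_{\partial_w}\chi=b_w\chi$ for $w\in\R^q$. Since $v=1$, the function $b_w$ has mean zero on each $\widetilde{L}\times\{e\}$. Let $u_w$ be the leafwise solution of $\operatorname{div}\operatorname{grad}u_w=b_w$ with mean zero. It is smooth, and linear in $w$. The splitting $\sigma(w)=\partial_w-\operatorname{grad}u_w$ has the required property. It is $\Gamma$-equivariant by the uniqueness of $u_w$, so it descends to the linear model.

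Two splittings differ by vector fields tangent to the leaves, and the leafwise divergence is linear over basic functions. Hence the required property is preserved by convex combinations with basic coefficients. Since $M/\F$ is a Hausdorff second countable orbifold, there is a partition of unity by basic functions subordinate to the linear models, and we use it to glue the local splittings.
\end{proof}

\section{Applications and examples}\label{S:6}

We close with some situations in which a stationary density appears naturally, and with an example concerning the exponent in the gap theorem.

\subsection{Calibrated foliations}

Edwards, Millett and Sullivan \cite{EMS} proved a homological criterion for stability when the bad set is compact. If the form in their criterion is pointwise positive on the leaves, then no compactness is needed. Such forms are closely tied to metrics with minimal leaves, see \cite{Ru,S2}.

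\begin{corollary}\label{Calibrated}
Let $\F$ be a compact foliation with oriented leaves of dimension $k$. Suppose that $\omega\in\Omega^k(M)$ is positive on $T\F$, and that $d\omega$ vanishes whenever $k$ of its arguments are tangent to $\F$. Then $\F$ is stable.
\end{corollary}

\begin{proof}
The restriction of $\omega$ to $T\F$ is a leafwise density. Near a leaf $L\subset U_0$ the foliation is a product $L\times E$, and $d\omega$ restricts to zero on $L\times I$ for every segment $I\subset E$. By Stokes' theorem the density is stationary, so Proposition \ref{Stationary} applies.
\end{proof}

\begin{example}
Let $(M,\eta)$ be any symplectic manifold. A foliation of $M$ by compact symplectic submanifolds of dimension $2m$ is stable, as one sees by taking $\omega=\eta^m$.
\end{example}

\begin{example}
Let $\F$ be a compact foliation by surfaces which admits a smooth leafwise metric whose Gaussian curvature $K$ is negative. The integral of $-K$ over a leaf $L$ is $-2\pi$ times the Euler characteristic of $L$, which is locally constant on $U_0$. So $-K$ times the area density is stationary, and $\F$ is stable.
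\end{example}

\subsection{Families of closed minimal submanifolds}

Let $X$ be a connected Riemannian manifold and let $1\leq k<\dim X$. Denote by $\pi:\mathrm{Gr}_k(TX)\to X$ the bundle of tangent $k$-planes. The \textbf{Gauss lift} of an immersion $\iota:\Sigma^k\to X$ is the map $p\mapsto d\iota(T_p\Sigma)$ into $\mathrm{Gr}_k(TX)$.

\begin{corollary}\label{Grassmann}
Suppose that a family of closed connected immersed minimal $k$-dimensional submanifolds of $X$ has embedded Gauss lifts, and that these are the leaves of a smooth foliation of $\mathrm{Gr}_k(TX)$. Then this foliation is stable, so the family is parametrized by an orbifold. Moreover, there is a constant $V>0$ such that every member of the family has volume $V/m$ for some positive integer $m$.
\end{corollary}

\begin{proof}
The projection $\pi$ immerses each leaf into $X$, so the metric of $X$ induces a leafwise density. Near a leaf with trivial holonomy, the leaves project to a smooth family of minimal immersions of a fixed closed manifold. Their volumes are constant by the first variation formula. Thus the density is stationary, and Proposition \ref{Stationary} applies to the connected manifold $\mathrm{Gr}_k(TX)$.
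\end{proof}

For $k=1$ this is Wadsley's theorem on the common period of geodesics \cite{W}, and for hypersurfaces the stability statement is due to Lange \cite[Thm.~1.8]{La}. The corollary covers all the dimensions in between, again with no compactness assumption on $X$.

\subsection{The integrability exponent}

Our last example is in the spirit of the noncompact examples of \cite{Re,E1}. It shows that the exponent in Corollary \ref{Gap} must depend on the codimension.

\begin{example}
Fix $d\geq1$. On $X=S^1\times\R^d\times\R^d$, with coordinates $(\theta,s,w)$, consider the vector field $\xi=\partial_\theta+\sum_iw_i\,\partial_{s_i}$. Its orbits in $\{w=0\}$ are circles. Put
$$P=\{(\theta,s,w)\in X:\ w\neq0,\ \langle s,w\rangle=0\}.$$
The flow of $\xi$ identifies $P\times\R$ with the open set $\{w\neq0\}$. Let $M$ be obtained by gluing $X$ and $P\times\R\mathrm{P}^1$ along $P\times\R$. This space is Hausdorff. Indeed, if two points do not lie together in one of these two open pieces, then they are separated by the continuous map $w:M\to\R^d$. Thus $M$ is a manifold, and it is foliated by circles in codimension $q=2d$.

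Let $\chi$ be the leafwise density on $X$ defined by $\chi(\xi)=(1+|s|^2)^{-1}$. On the orbit through $(\theta,s,w)\in P$, parametrized by the time $t$, it equals
$$\frac{|dt|}{1+|s|^2+t^2|w|^2}=\frac{|du|}{(1+|s|^2)u^2+|w|^2},\qquad u=1/t.$$
So $\chi$ extends to a smooth leafwise density on $M$. For $w\neq0$ we get
$$\vol(\theta,s,w)=\frac{\pi}{|w|\sqrt{1+|s^{\perp}|^2}},$$
where $s^\perp$ is the component of $s$ orthogonal to $w$. Hence the bad set is $\{w=0\}$, and near each of its points the volume is comparable to $|w|^{-1}$. This foliation is not stable, although $\vol\in L^p_{\mathrm{loc}}(M)$ for every $0<p<q/2$.
\end{example}

\begin{remark}
For even $q$, the best exponent in Corollary \ref{Gap} therefore lies between $q/2$ and $q(2q-1)$. We have not determined it. Its value plays no role in Theorem \ref{Main}.
\end{remark}

\end{document}
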